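\documentclass[12pt]{amsbook}
\usepackage{amssymb}
\renewcommand{\thesection}{\arabic{chapter}.\arabic{section}}
\numberwithin{equation}{chapter}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{dfi}[thm]{Definition}
\def\R{\mathbb R}\def\C{\mathbb C}
\def\A{\mathcal A}\def\B{\mathcal B}\def\M{\mathcal M}
\def\z{\mathfrak z}\def\one{\mathbf 1}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\diam{\operatorname{diam}}\def\supp{\operatorname{supp}}
\def\prf{\noindent{\bf Proof.} }

\begin{document}

\begin{center}
{\bf\Large CHERENKOV RESONANCES\\ AND THE CONTINUATION OF THE MASS SHELL\\
BEYOND THE SPEED OF LIGHT\\ IN NON-RELATIVISTIC QED\\}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\bigskip

\noindent{\bf Abstract.} We study a spinless non-relativistic charge of mass $1$, minimally coupled to the quantized electromagnetic field, with an analytic ultraviolet cutoff and without infrared cutoff. Let $H(p)$ be the hamiltonian at total momentum $p$, and let the fine structure constant $\alpha$ be small. We prove:

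(1) The mass shell $E(p)=\inf\operatorname{spec}H(p)$, $0\le p<1$, continues analytically around the threshold $p=1$ to real momenta $p>1$. There $\Im E(p)<0$, and to first order in $\alpha$ the width is the Frank--Tamm rate of Cherenkov emission, with recoil.

(2) For $p>1$, the number $E(p)$ is a resonance of $H(p)$. A dense family of matrix elements of the resolvent continues through the real axis up to $E(p)$. The vacuum element is singular at $E(p)$. The singularity is not a pole, but has a complex infrared exponent.

(3) The survival amplitude of the fast charge equals $e^{-itE(p)}+o(1)$ as $\alpha\to0$, uniformly in time.

This proves a conjecture of T.~Chen for momenta bounded away from the threshold. Complex dilation does not uncover this resonance. We use instead a convergent expansion in photon lines, in which each momentum contour is chosen according to the energy of the surrounding photons.

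\tableofcontents

\chapter{INTRODUCTION}

A non-relativistic charge coupled to the radiation field has a conserved total momentum, so its hamiltonian decomposes into fibre hamiltonians $H(p)$. We set $\hbar$, the bare mass and the speed of light equal to $1$. For $p<1$ the charge is slower than light, and the bottom of the spectrum of $H(p)$ is the energy of a dressed particle. For $p>1$ it outruns its own field and can emit photons without any external force. The model then describes Cherenkov radiation in a non-dispersive medium.

\section{Physical motivation and main results}

Chen \cite{ch1} constructed the dressed particle for small momenta and proved that its energy is twice differentiable, uniformly in an infrared cutoff. He conjectured that Cherenkov emission turns this energy into a resonance once the momentum reaches $1$, and he left the problem open \cite[Sections 1.1 and 3.4]{ch1}. It raises three questions.

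(1) Does the mass shell have a continuation to superluminal momenta?

(2) If so, is the continued value a resonance of $H(p)$, and what does the infrared catastrophe do to the resonance pole?

(3) Does this value govern the decay of a fast charge?

We answer all three at small, fixed coupling. The mass shell of the slow charge and the resonance of the fast charge are two parts of one analytic function. The pole is replaced by a singularity whose exponent is, to leading order, the Bloch--Nordsieck exponent continued to a superluminal velocity. The precise statements are in Chapter~\ref{ch:main}.

\section{Expansion in photon lines}

\subsection{Main problems}
Let $H_f$ and $P_f$ be the energy and the momentum of the field, and let $p$ point along the third axis. Up to a constant, the free hamiltonian is $H_f-pP_{f,3}+\frac12P_f^2$.

(i) For $p>1$ the operator $H_f-pP_{f,3}$ takes both signs at arbitrarily low photon energies. After a complex dilation, the free spectrum therefore fills a region whose boundary is smooth at the unperturbed eigenvalue. The expected resonance lies inside this region. The renormalization group of \cite{bfs1,bfs2,ch1} needs a cone with a sharp tip.

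(ii) One can open such a cone by shifting every photon momentum by $i\theta|k|$ in the direction of motion. But then $P_f$ acquires the imaginary part $\theta H_f$, and the recoil energy contains the term $-\frac12\theta^2H_f^2$. The deformed operator is unstable on states with many photons.

(iii) As in \cite{ch1}, the coupling to soft photons is marginal.

\subsection{New techniques}
We write the semigroup as the partition function of a gas of photon lines on the time axis. Problem (iii) then only means that a line of length $\tau$ has weight of order $\tau^{-2}$, which is summable. Problems (i) and (ii) are solved by two devices.

(I) We give each line an integer label, drawn from a Poisson law whose mean is its energy times its length. The labels record the energy, but they do not change when contours move. We can therefore shift just those lines which spend a fixed fraction of their life in surroundings of low energy. For the other lines, dilation is enough. A packing estimate shows that the shifted lines never accumulate enough energy to cause the instability in (ii).

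(II) The interpolation used in a cluster expansion would destroy this estimate. We therefore first link the lines at random, with probabilities determined by the labels. This inserts a factor $1$, but it produces a repulsion between unlinked groups of lines. The repulsion restores stability.

\section{Related recent results}

For slow charges, the results of \cite{ch1} were developed in \cite{bcfs,ch2,fp} and used for scattering theory in \cite{cfp}. Absence of Fock ground states is proved in \cite{hh}, and infrared renormalized ground states at any coupling are constructed in \cite{hs}. Resonances of confined atoms are treated in \cite{bfs1,bfs2,si}. There problem (i) does not occur.

The closest result for fast particles is due to De Roeck, Fr\"ohlich and Pizzo \cite{dfp}. In a scalar model, they exclude regular mass shells near the free parabola for $p>1$. They do not construct a resonance. For the polaron, whose bosons are massive, see \cite{mi,sc}. The emission rate goes back to Frank and Tamm \cite{ft}, and its recoil correction to Ginzburg \cite{gi}. We know of no earlier construction of the Cherenkov resonance for a massless field.

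The closest method is that of Abdesselam and Hasler \cite{ah}, see also \cite{ab}. They proved analyticity of the subluminal mass shell of the Nelson model, and we take from them the idea of applying the forest formula to a gas of boson lines. The use of unit cells to control local factorials comes from \cite{gjs}. The random links are those of Fortuin and Kasteleyn \cite{fk}, and the packing estimate is of Carleson type. To our knowledge, their use for the choice of contours is new.

\chapter{THE MODEL HAMILTONIAN}

\section{The physical system}

For $k\in\C^3$ with $\Re(k\cdot k)>0$, put
\[
\omega(k)=(k\cdot k)^{1/2},\qquad \Pi(k)=\one-\frac{k\otimes k}{\omega(k)^2}.
\]
The dot product is always bilinear. Let $\mathcal F$ be the Fock space over the transverse fields in $L^2(\R^3;\C^3)$, with vacuum $\Omega$. The vector-valued creation and annihilation operators satisfy $[a_i(k),a_j^*(k')]=\Pi_{ij}(k)\delta(k-k')$. We set
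\[
H_f=\int|k|\,a^*(k)\cdot a(k)\,d^3k,\qquad P_f=\int k\,\big(a^*(k)\cdot a(k)\big)\,d^3k,
\]
\[
A=\int g(k)\big(a(k)+a^*(k)\big)\,d^3k,\qquad g(k)=\frac{\kappa(|k|)}{2\pi\sqrt{|k|}}.
\]
By rotation invariance, we may take the total momentum to be $pe_3$. The fibre hamiltonian is
\begin{equation}
H(p)=\tfrac12\big(pe_3-P_f-\sqrt\alpha\,A\big)^2+H_f .
\end{equation}
For small $\alpha$ it is defined by a closed form on the form domain of $H_f+P_f^2$. This is the spinless model of \cite{ch1} with the infrared cutoff removed. As usual in the theory of resonances, the ultraviolet cutoff is analytic.

\begin{hyp}
For some $\eta_0\in(0,\pi/4)$, the function $\kappa$ is holomorphic in the sector $|\arg w|<\eta_0$ and real on $\R_+$. In this sector, $\kappa(w)\to1$ as $w\to0$, and $|\kappa(w)|\le C_me^{-m|w|}$ for every $m>0$.
\end{hyp}

An example is $\kappa(w)=e^{-w^2/\Lambda^2}$, with any $\Lambda>0$. We denote the vacuum expectation of $H(p)$ by
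\[
E_b=\frac{p^2}2+\frac\alpha\pi\int_0^\infty r\,\kappa(r)^2\,dr .
\]

\section{A dense set of vectors}

For a polynomial map $Q:\C^3\to\C^3$ with $|Q(k)|\le e^{|k|}$, let
\[
\Psi_Q=\exp\Big(\sqrt\alpha\int g(k)\,Q(k)\cdot a^*(k)\,d^3k\Big)\Omega .
\]
Let $\mathcal D$ be the span of these vectors. It contains $\Omega=\Psi_0$, and it is dense for $\alpha>0$. Indeed, a small multiple of any polynomial is allowed, so the closure of $\mathcal D$ contains all derivatives with respect to $Q$ at $Q=0$. Moreover, $g$ times the polynomials is dense in $L^2$, because $g$ decays exponentially and is nonzero almost everywhere.

\chapter{STATEMENT AND DISCUSSION OF THE MAIN THEOREMS}\label{ch:main}

Let $\mathcal P=\{p\in\C:\ \Re p\ge0,\ \Im p\ge0,\ p\ne1\}$.

\begin{thm}\label{thm1}
There are functions $E_n$, holomorphic in a neighbourhood of $\mathcal P$, with the following properties. For every compact $\mathcal K\subset\mathcal P$ there is $\alpha_0>0$ such that
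\[
E(p,\alpha)=\frac{p^2}2+\sum_{n\ge1}\alpha^nE_n(p)
\]
converges uniformly for $|\alpha|\le\alpha_0$ and $p$ in a neighbourhood of $\mathcal K$. Let $0<\alpha\le\alpha_0$, and let $p\in\mathcal K$ be real.

{\rm(i)} If $p<1$, then $E(p,\alpha)=\inf\operatorname{spec}H(p)$.

{\rm(ii)} If $p>1$, then $\Gamma:=-2\Im E(p,\alpha)$ is positive, and
\begin{equation}\label{width}
\Gamma=\alpha p\int_0^{2(p-1)}\kappa(r)^2\Big(1-\frac{(1+r/2)^2}{p^2}\Big)dr+O(\alpha^2).
\end{equation}
\end{thm}

The next theorem is our central result. It identifies $E(p,\alpha)$ as a resonance.

\begin{thm}\label{thm2}
Let $1<p_1<p_2$ and $\gamma_0>0$. There are $\gamma\in(0,\gamma_0)$ and $\alpha_0,C>0$ such that the following holds for $p\in[p_1,p_2]$ and $0<\alpha\le\alpha_0$. Put $E=E(p,\alpha)$ and
\[
\mathbb H=\big\{z\in\C:\ \Im\big(e^{i\gamma}(z-E)\big)>0\big\}.
\]

{\rm(i)} For $\Psi,\Psi'\in\mathcal D$, the function $\langle\Psi',(H(p)-z)^{-1}\Psi\rangle$ continues analytically from $\mathbb H\cap\{\Im z>0\}$ to $\mathbb H$. In particular, $H(p)$ is purely absolutely continuous on $(\Re E-\frac\Gamma2\cot\gamma,\infty)$.

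{\rm(ii)} Let $G(z)$ be this continuation for $\Psi=\Psi'=\Omega$. On the ray $z=E+ie^{-i\gamma}w$, $w>0$,
\begin{equation}\label{expo}
\limsup_{w\downarrow0}\left|\frac{\log\big((E-z)G(z)\big)}{\log w}-\alpha\beta(p)\right|\le C\alpha^2,
\end{equation}
where the logarithm is a continuous branch and
\[
\beta(p)=\frac1\pi\Big(\frac1p\log\frac{p+1}{p-1}-2\Big)+\frac ip .
\]
The point $E$ is a singularity of $G$, and it is not a pole.
\end{thm}

\begin{thm}\label{thm3}
Fix $p>1$. As $\alpha\downarrow0$, the total variation distance between the spectral measure of $H(p)$ in the vector $\Omega$ and the measure
\[
\frac1\pi\,\frac{\Gamma/2}{(\lambda-\Re E)^2+\Gamma^2/4}\,d\lambda
\]
tends to zero. Consequently,
\[
\lim_{\alpha\downarrow0}\ \sup_{t\ge0}\big|\langle\Omega,e^{-itH(p)}\Omega\rangle-e^{-itE(p,\alpha)}\big|=0 .
\]
\end{thm}

\section{Cherenkov radiation}

A photon of energy $r$ can be emitted at the angle whose cosine is $(1+r/2)/p$. The bracket in (\ref{width}) is the squared sine of this angle, so (\ref{width}) is the rate of \cite{ft,gi}. The theorems go beyond this first-order formula. At fixed $\alpha$, the resonance is an exactly defined point. Its position is given by the same convergent series as the energy of the stable particle.

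\section{The infrared catastrophe}

For $p<1$, the Bloch--Nordsieck exponent \cite{bn} is
\begin{equation}\label{beta}
\beta(p)=\frac1\pi\Big(\frac1p\log\frac{1+p}{1-p}-2\Big).
\end{equation}
The function in Theorem~\ref{thm2} is its continuation through the upper half-plane. Thus the unstable charge is still an infraparticle. Since $\beta(p)$ is not real, the phase of the would-be residue winds infinitely often as $z\to E$.

\section{Scope}

The bound $\alpha_0$ deteriorates as $p\to1$. We pass around the threshold and do not analyze the transition region itself. We use the word resonance for a singularity of the continued resolvent, and we do not claim that $E$ is an eigenvalue of a dilated hamiltonian. The continuation is obtained in the half-plane $\mathbb H$ only. We expect the exact exponent in (\ref{expo}) to be $\alpha\beta(\partial_pE)$, but we prove only the first order.

\section{The proof idea}

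We rotate both time and photon momenta into the complex plane, and consider the vacuum amplitude $Z(T)$ of the resulting semigroup. Its Laplace transform is the continued resolvent. The goal is
\[
\log Z(T)=-T\zeta(E-E_b)+O(\alpha\log T),
\]
where $\zeta$ is the direction of time. Chapter~\ref{ch:lines} expands $Z$ in photon lines. Chapter~\ref{ch:poly} rewrites this expansion as a polymer gas. Chapter~\ref{ch:stab} chooses the contours and proves the key stability bound. Chapter~\ref{ch:conv} proves convergence, and Chapter~\ref{ch:proof} deduces the theorems. Two counting lemmata are proved in the appendix.

\chapter{COMPLEX DEFORMATION AND PHOTON LINES}\label{ch:lines}

\section{The deformed semigroup}

For $(p,\zeta,\nu)\in\C^3$ put $b_1=\zeta\nu$ and $b_2=\zeta\nu^2$. We call the triple {\bf sectorial} if
\[
|\arg\nu|<\eta_0,\qquad\Re b_1>0,\qquad\Re b_2>0 .
\]
Let $g_\nu(k)=\nu\kappa(\nu|k|)/(2\pi\sqrt{|k|})$. We define $A_\nu$ by replacing $g$ with $g_\nu$ in $A$. We define $\Psi_Q^\nu$ by replacing $g(k)Q(k)$ with $g_\nu(k)Q(\nu k)$ in $\Psi_Q$. Set
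\begin{equation}
K=b_1(H_f-pP_{f,3})+\frac{b_2}2P_f^2-\zeta\sqrt\alpha\,(pe_3-\nu P_f)\cdot A_\nu+\frac{\zeta\alpha}2:\!A_\nu^2\!:
\end{equation}
and
\[
Z(T)=\big\langle\Psi_{Q'}^{\bar\nu},e^{-TK}\Psi_Q^\nu\big\rangle .
\]
For complex $\alpha$, the left vector is formed with the complex conjugate of $\sqrt\alpha$.

\begin{lm}\label{lm:sect}
For every compact set of sectorial triples there are $\alpha_1,C>0$ such that, for $|\alpha|<\alpha_1$, the operator $K$ is m-sectorial and $\Re K\ge-C$. The function $Z(T)$ is holomorphic in $(p,\zeta,\nu,\alpha)$. It is locally independent of $\nu$, and it depends on $T$ and $\zeta$ only through $T\zeta$.
\end{lm}

\prf Let $Y=H_f+P_f^2+1$. The first two terms of $K$ are bounded by $CY$ as forms, and their real part is at least $C^{-1}Y-C$. The standard bound $\|A_\nu(H_f+1)^{-1/2}\|\le C$ shows that the last two terms are form bounded by $C|\alpha|^{1/2}Y$. So $K$ is a holomorphic family of type (B) in $(p,\zeta,\nu,\sqrt\alpha)$, and its semigroup is holomorphic in these parameters \cite[Chapters VII and IX]{ka}. Conjugation with the photon parity shows that $Z$ is even in $\sqrt\alpha$.

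For $\nu>0$, the unitary dilation $f(k)\mapsto\nu^{3/2}f(\nu k)$ maps $\zeta(H(p)-E_b)$ to $K$, and $\Psi_Q$ to $\Psi_Q^\nu$. A change of $\nu$ by a positive factor is implemented in the same way when $\nu$ is complex. Hence $\partial_\nu Z=0$. The last assertion holds because $K/\zeta$ does not depend on $\zeta$. \qed

\section{Diagrams}

Let $T=N$ be a positive integer. A {\bf line} $l$ has a momentum $k_l\in\R^3$ and two ends, at times $t_l^-<t_l^+$ in $[0,N]$. We write $\tau_l=t_l^+-t_l^-$ and $\omega_l=\omega(k_l)$. The line carries the matrix
\[
D(k_l)=\frac{\nu^2\kappa(\nu\omega_l)^2}{4\pi^2\omega_l}\,\Pi(k_l),
\]
with one index at each end. The field momentum at time $t$ is
\[
P(t)=\sum_lk_l\,\one_{[t_l^-,t_l^+)}(t).
\]
In a {\bf diagram}, each end is of one of three kinds.

(a) A {\it free} end, at time $t$, is contracted with $\zeta(pe_3-\nu P(t))$.

(b) A {\it contact} end is paired with an end of another line. The two have the same time, and their indices are contracted with the factor $-\zeta$.

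(c) A {\it boundary} end is an initial end at time $0$, contracted with $Q(\nu k_l)$, or a final end at time $N$, contracted with $\overline{Q'(\overline{\nu k_l})}$.

There is one time integration for each free end and one for each contact pair. We call these times {\it vertex times}. The Dyson expansion, the pull-through formula and Wick's theorem give the Taylor series
\begin{equation}\label{dyson}
Z(N)=\sum_{n\ge0}\frac{\alpha^n}{n!}\sum_{\substack{\text{diagrams with}\\ n\text{ numbered lines}}}\int
e^{-b_1\sum_l\tau_l(\omega_l-pk_{l,3})-\frac{b_2}2\int P\cdot P\,dt}\;\mathcal V .
\end{equation}
Here $\mathcal V$ is the full contraction of the matrices $D(k_l)$, and the integral runs over all momenta and vertex times. Since $D(k)k=0$, it does not matter whether $P$ is evaluated just before or just after a free end. Each coefficient in (\ref{dyson}) converges absolutely, by the decay of $\kappa$.

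\chapter{THE POLYMER EXPANSION}\label{ch:poly}

All identities in this chapter hold order by order in $\alpha$.

\section{Cells, molecules and labels}

Divide $[0,N]$ into unit {\bf cells}, numbered $1,\dots,N$. Boundary ends belong to the cells $1$ and $N$. Let $J_l$ be the smallest interval of cells containing both ends of $l$, and let $\ell_l$ be its length. Then
\[
\ell_l-2\le\tau_l\le\ell_l .
\]
Call two lines adjacent if they have ends in a common cell. The connected components of a diagram under this relation are its {\bf molecules}. The {\bf support} of a set of lines is the set of cells containing their ends. Different molecules have disjoint supports, and each contact pair lies within one molecule.

For every line we insert
\begin{equation}
1=\sum_{n_l\ge0}\pi_{n_l}(\omega_l\ell_l),\qquad\pi_n(x)=e^{-x}\frac{x^n}{n!}.
\end{equation}
We call $n_l$ the {\bf label} of $l$, and we put $\varrho_l=n_l/\ell_l$. For a set $\A$ of lines, let $P_\A(t)$ be its contribution to $P(t)$, and let
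\[
h_\A(t)=\sum_{l\in\A}\varrho_l\,\one_{J_l}(t).
\]
The function $h_\A$ is a proxy for the energy of $\A$. It does not depend on the momenta.

\section{Random links}

For each pair of molecules put $u_{\M\M'}=\int h_\M h_{\M'}\,dt$, and insert
\[
1=e^{-u_{\M\M'}}+(1-e^{-u_{\M\M'}}).
\]
We regard the second term as a link. The connected components of the resulting graph are called {\bf groups}. Summing over all graphs with given groups yields
\begin{equation}\label{fk}
1=\sum_{\text{partitions into groups}}\ \prod_\A\chi(\A)\prod_{\A<\B}e^{-\int h_\A h_\B\,dt}.
\end{equation}
Here $\chi(\A)$ is the probability that the molecules of $\A$ form a connected graph when links are present independently, with probabilities $1-e^{-u}$. A connected graph contains a spanning tree, so
\begin{equation}\label{chi}
0\le\chi(\A)\le\sum_{\text{trees on }\A}\ \prod_{\{\M,\M'\}\in\text{tree}}u_{\M\M'}.
\end{equation}

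\section{Interpolation between groups}

Let $\sigma=(\sigma_{\A\B})$ be a symmetric matrix indexed by the groups, with $\sigma_{\A\A}=1$. Define
\begin{equation}\label{S}
S(\sigma)=b_1\sum_l\tau_l(\omega_l-pk_{l,3})+\frac{b_2}2\sum_{\A,\B}\sigma_{\A\B}\int P_\A\cdot P_\B\,dt
+\sum_{\A<\B}\sigma_{\A\B}\int h_\A h_\B\,dt .
\end{equation}
Let $\mathcal V(\sigma)$ be the contraction in which a free end of the group $\A$ at time $t$ carries $\zeta V_\A(t)$, where
\[
V_\A(t)=pe_3-\nu\sum_\B\sigma_{\A\B}P_\B(t).
\]
Put $\Phi(\sigma)=e^{-S(\sigma)}\mathcal V(\sigma)$. If all entries of $\sigma$ equal $1$, this is the integrand of (\ref{dyson}) times the last product in (\ref{fk}). If $\sigma$ is block diagonal, $\Phi$ factorizes over the blocks.

We use the forest formula of Brydges--Kennedy and Abdesselam--Rivasseau \cite{bk,ar}. It states that, for smooth $\Phi$,
\[
\Phi(1)=\sum_{\text{forests }\mathcal T}\int_{[0,1]^{\mathcal T}}ds\;(\partial_{\mathcal T}\Phi)(\sigma^s),\qquad
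\partial_{\mathcal T}=\prod_{\{\A,\B\}\in\mathcal T}\frac\partial{\partial\sigma_{\A\B}} .
\]
The entry $\sigma^s_{\A\B}$ is the minimum of $s$ along the path from $\A$ to $\B$ in $\mathcal T$, and it is $0$ if there is no path.

The trees of a forest interact only through the condition that their supports are disjoint. Therefore
\begin{equation}\label{polymer}
Z(N)=\sum_{\{X_1,\dots,X_j\}\text{ pairwise disjoint}}\ \prod_i\z(X_i),
\end{equation}
where the $X_i$ are nonempty sets of cells. The activity $\z(X)$ is obtained as follows. Sum, with the factor $\alpha^n/n!$, over all labelled diagrams with $n$ lines and support $X$. Sum also over their partitions into groups, and over the trees $\mathcal T$ on the groups. Then integrate
\begin{equation}\label{integrand}
\prod_\A\chi(\A)\prod_l\pi_{n_l}(\omega_l\ell_l)\;(\partial_{\mathcal T}\Phi)(\sigma^s)
\end{equation}
over $s$, the vertex times and the momenta.

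The Taylor coefficients of $\z(X)$ are holomorphic in the sectorial parameters. For $Q=Q'=0$, the activity is translation invariant and independent of $N$. For general $Q,Q'$, it differs from this one only if $X$ contains cell $1$ or cell $N$.

\chapter{CHOICE OF CONTOURS AND STABILITY}\label{ch:stab}

\section{Admissible parameters}

For $M\ge2$, put
\begin{equation}\label{consts}
\theta=\min\Big\{\frac1{200M^5},\frac{\eta_0}4\Big\},\qquad\mu_0(M)=\frac\theta{80M^3}.
\end{equation}
For $0<\mu\le\mu_0(M)$, let $\mathfrak A(M,\mu)$ be the set of triples satisfying
\begin{gather}
|p|,|b_1|,|b_2|\le M,\qquad\tfrac12\le|\nu|\le2,\qquad|\arg\nu|\le\tfrac12\eta_0,\qquad\Re b_2\ge1/M,\nonumber\\
\Im(b_1p)-|b_1|\ge1/M,\qquad\Re b_1\ge\mu,\qquad|\Re(b_1p)|\le M\mu .\label{typeII}
\end{gather}
The first inequality in the line (\ref{typeII}) expresses that the charge is faster than light.

\begin{dfi}
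A sectorial triple is of {\bf type I} if $\Re b_1>|\Re(b_1p)|$. It is of {\bf type II} if it is an interior point of some $\mathfrak A(M,\mu)$. Triples of either type are called {\bf admissible}.
\end{dfi}

The admissible set is open. Below, constants may depend on a compact subset of it. They never depend on $N$, $\alpha$, $Q$ or $Q'$.

\section{The contours}

Fix all the data in (\ref{integrand}) except the momenta. For type I we keep the momenta real. Suppose now that the parameters lie in $\mathfrak A(M,\mu)$. For a group $\A$, let
\[
L_\A=\{t:\ h_\A(t)\le1\}
\]
be the set of times at which its energy is low. A line $l\in\A$ is {\bf exposed} if
\[
|J_l\cap L_\A|\ge\frac{\ell_l}{8M},
\]
and {\bf hidden} otherwise. This classification does not involve the momenta. We move the contour of $k_l$ to
\begin{equation}
k_l=q_l+iy_le_3,\qquad
y_l=\begin{cases}\theta\min(r_l,\varrho_l)&\text{if $l$ is exposed},\\ 0&\text{if $l$ is hidden},\end{cases}
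\end{equation}
where $q_l\in\R^3$ and $r_l=|q_l|$.

For $0\le y\le\theta r$, the formula $\omega^2=r^2-y^2+2iq_3y$ gives
\begin{equation}\label{omega}
|\omega|^2\le r^2+y^2,\qquad\Re\omega\ge(1-\theta^2)r,\qquad|\Im\omega|\le y,\qquad|\arg\omega|\le\theta .
\end{equation}
Hence, for $(q_{l,1},q_{l,2})\ne0$, the integrand is holomorphic in $k_{l,3}$ between the two contours. The shifts are bounded, and $\kappa$ decays faster than any exponential. By Cauchy's theorem, applied to one line at a time, the integral is unchanged. Each Jacobian is at most $2$ in modulus.

\section{The stability bound}

For $u\in[0,1]$, keep the edges of $\mathcal T$ with parameter $s>u$. This splits the groups into {\it blocks} $\mathfrak b$, and
\begin{equation}\label{blocks}
\sigma^s_{\A\B}=\int_0^1du\;\one(\A\text{ and }\B\text{ lie in the same block}).
\end{equation}
Put $P_{\mathfrak b}=\sum_{\A\in\mathfrak b}P_\A$ and
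\[
U(t)=\int_0^1du\sum_{\mathfrak b}|P_{\mathfrak b}(t)|^2 .
\]
By (\ref{blocks}) and the Cauchy--Schwarz inequality,
\begin{equation}\label{V}
|V_\A(t)|\le|p|+|\nu|\,U(t)^{1/2}.
\end{equation}

\begin{lm}\label{lm:key}
For parameters in $\mathfrak A(M,\mu)$, on the shifted contours,
\[
\Re S(\sigma^s)\ge\frac1{8M}\int U\,dt+\sum_l\Big(\frac\mu2r_l\ell_l-3r_l-\frac\mu{16}n_l+\varepsilon_l\Big),
\]
where
\[
\varepsilon_l=\begin{cases}-\dfrac\mu8\,r_l\ell_l&\text{if $l$ is hidden},\\[2mm]
\dfrac\theta{2M}\min(r_l\ell_l,n_l)-M\mu\,r_l\ell_l&\text{if $l$ is exposed}.\end{cases}
\]
\end{lm}

\prf Write $P_{\mathfrak b}=P'_{\mathfrak b}+iP''_{\mathfrak b}$ with real vectors $P'_{\mathfrak b},P''_{\mathfrak b}$, and put $\beta_0=\Re(b_1p)$.

(I) {\it The linear terms.} By (\ref{typeII}) and (\ref{omega}),
\[
\Re\big[b_1(\omega_l-pk_{l,3})\big]\ge\frac\mu2r_l+\frac{y_l}M-\beta_0q_{l,3}.
\]
Since $\tau_l\ge\ell_l-2$, the real part of the first sum in (\ref{S}) is at least
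\begin{equation}\label{lin}
\sum_l\Big(\frac\mu2r_l\ell_l+\frac{y_l\ell_l}M-3r_l\Big)-\int dt\int_0^1du\sum_{\mathfrak b}\beta_0P'_{\mathfrak b,3}.
\end{equation}

(II) {\it The recoil term.} By (\ref{blocks}), the second sum in (\ref{S}) equals $\int dt\int du\sum_{\mathfrak b}\frac{b_2}2P_{\mathfrak b}\cdot P_{\mathfrak b}$. The bounds $\Re b_2\ge1/M$ and $|b_2|\le M$ give
\begin{equation}\label{rec}
\Re\Big(\frac{b_2}2P_{\mathfrak b}\cdot P_{\mathfrak b}\Big)\ge\frac{|P_{\mathfrak b}|^2}{8M}+\frac{|P'_{\mathfrak b}|^2}{8M}-2M^3|P''_{\mathfrak b}|^2 .
\end{equation}
The first term on the right produces $\frac1{8M}\int U\,dt$.

(III) {\it The real part of the momentum.} We combine the second term of (\ref{rec}) with the last term of (\ref{lin}). Fix $t$, $u$ and a block $\mathfrak b$. If some group in $\mathfrak b$ has $h_\A(t)>1$, then completing the square gives
\[
\frac{|P'_{\mathfrak b}|^2}{8M}-\beta_0P'_{\mathfrak b,3}\ge-2M\beta_0^2\ge-2M^3\mu^2\sum_{\A\in\mathfrak b}h_\A(t).
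\]
Otherwise $t\in L_\A$ for all $\A\in\mathfrak b$, and the same expression is at least
\[
-M\mu\sum_{\A\in\mathfrak b}\sum_{l\in\A}r_l\,\one_{J_l\cap L_\A}(t).
\]
We have $\int h_\A\,dt=\sum_{l\in\A}n_l$ and $2M^3\mu\le\frac1{16}$. So the total contribution is at least
\[
-\frac\mu{16}\sum_ln_l-M\mu\sum_\A\sum_{l\in\A}r_l\,|J_l\cap L_\A| .
\]
In the last sum, a hidden line costs at most $\frac\mu8r_l\ell_l$, and an exposed line at most $M\mu r_l\ell_l$.

(IV) {\it The imaginary part of the momentum.} Let $Y_\A=\sum_{l\in\A}y_l\one_{J_l}$. Then $Y_\A\le\theta h_\A$ and $|P''_{\mathfrak b}|\le\sum_{\A\in\mathfrak b}Y_\A$. By (\ref{blocks}),
\[
2M^3\int_0^1du\sum_{\mathfrak b}|P''_{\mathfrak b}|^2\le2M^3\sum_\A Y_\A^2+4M^3\theta^2\sum_{\A<\B}\sigma^s_{\A\B}h_\A h_\B .
\]
As $4M^3\theta^2\le1$, the second term is absorbed by the repulsion in (\ref{S}).

For the first term, fix $l\in\A$. Consider the exposed lines $l'\in\A$ such that $\ell_{l'}\le\ell_l$ and $J_{l'}$ overlaps $J_l$. They lie in the concentric interval $3J_l$, and each of them satisfies
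\[
y_{l'}\ell_{l'}\le\theta\varrho_{l'}\ell_{l'}\le8M\theta\,\varrho_{l'}\,|J_{l'}\cap L_\A| .
\]
Since $h_\A\le1$ on $L_\A$, summation gives the packing estimate
\[
\sum_{l'}y_{l'}\ell_{l'}\le8M\theta\int_{3J_l\cap L_\A}h_\A\,dt\le24M\theta\,\ell_l .
\]
Expanding the square and ordering each pair of lines by length, we find
\[
2M^3\int Y_\A^2\,dt\le96M^4\theta\sum_{l\in\A}y_l\ell_l\le\frac1{2M}\sum_{l\in\A}y_l\ell_l .
\]
This uses half of the gain $y_l\ell_l/M$ in (\ref{lin}). For an exposed line, the other half equals $\frac\theta{2M}\min(r_l\ell_l,n_l)$. Collecting the terms proves the lemma. \qed

\begin{prp}\label{prp:stab}
Every admissible triple has a neighbourhood, constants $\delta,C>0$ and a function $\mathsf w\ge0$ such that, on the chosen contours,
\[
\big|e^{-S(\sigma^s)}\big|\prod_l|\pi_{n_l}(\omega_l\ell_l)|\le e^{-\delta\int U\,dt}\prod_l\mathsf w(r_l,n_l,\ell_l)
\]
for all parameters in the neighbourhood, and
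\begin{equation}\label{wsum}
\sum_{n\ge0}\mathsf w(r,n,\ell)\,e^{2\delta(n+r\ell)}\le Ce^{Cr-\delta r\ell}.
\end{equation}
\end{prp}

\prf Write $x=r\ell$, and recall that $\sum_n\pi_n(x)e^{tn}=\exp(x(e^t-1))$.

For type I, we have $\Re S\ge\delta_1\int U\,dt+\delta_1\sum_lr_l\tau_l$ for some $\delta_1>0$. Take $\mathsf w=\pi_n(x)e^{2\delta_1r-\delta_1x}$ and $\delta\ll\min(\delta_1,1)$.

For type II, take $\delta=\mu/64$. Let $\mathsf w$ be the sum of the two bounds that Lemma~\ref{lm:key} gives for a hidden and for an exposed line. The hidden term contributes to (\ref{wsum}) at most
\[
e^{3r}\sum_n\pi_n(x)\exp\Big(-\frac{11\mu}{32}x+\frac{3\mu}{32}n\Big)\le e^{3r-\mu x/8}.
\]
For an exposed line, (\ref{omega}) gives $|\pi_n(\omega\ell)|\le\pi_n(x)e^{\theta^2(n+x)}$. Put $\theta_1=\theta/(2M)$. By (\ref{consts}), $\theta^2+(M+1)\mu\le\theta_1/10$. So the exposed term contributes at most
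\[
e^{3r}\sum_n\pi_n(x)\,e^{\theta_1(n+x)/10}\big(e^{-\theta_1x}+e^{-\theta_1n}\big)\le2e^{3r-\theta_1x/3}.
\]
Since $\theta_1/3\ge\mu/8\ge\delta$, this proves (\ref{wsum}). \qed

\chapter{CONVERGENCE OF THE EXPANSION}\label{ch:conv}

\section{Bounds on the activities}

For $R\ge1$, let
\[
W_R(x)=1+\frac{\min(x,R)^2}R .
\]
This weight is increasing, and it satisfies
\begin{equation}\label{W}
\sum_{\ell\ge1}\frac{W_R(\ell)}{\ell^2}\le4,\qquad W_R(x_1+\dots+x_n)\le\prod_{i=1}^n2W_R(x_i).
\end{equation}
The second bound follows from the Cauchy--Schwarz inequality and $n\le2^n$. We write $\diam X=\max X-\min X+1$.

\begin{prp}\label{prp:act}
On each compact set of admissible parameters there are $\alpha_0,C>0$ such that, for $|\alpha|\le\alpha_0$, all $R\ge1$ and all cells $j$,
\[
\sum_{X\ni j}|\z(X)|\,e^{|X|}\,W_R(\diam X)\le C|\alpha| .
\]
The series defining $\z(X)$ converges absolutely on the chosen contours.
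\end{prp}

\prf By compactness, we may work in a neighbourhood provided by Proposition~\ref{prp:stab}.

(I) {\it The derivatives.} To a line $l$ we associate the following function of a cell $\Delta$:
\[
v_l(\Delta)=(r_l+\varrho_l)\,\one(\Delta\subset J_l)+\#\{\text{ends of }l\text{ in }\Delta\}.
\]
Its sum over all cells is $\|v_l\|=r_l\ell_l+n_l+2$. For a set $\A$ of lines put $v_\A=\sum_{l\in\A}v_l$, and write $\langle v,v'\rangle=\sum_\Delta v(\Delta)v'(\Delta)$. Then $u_{\M\M'}\le\langle v_\M,v_{\M'}\rangle$.

A derivative $\partial/\partial\sigma_{\A\B}$ acts in one of two ways. It may bring down the factor $-\int(b_2P_\A\cdot P_\B+h_\A h_\B)\,dt$. Or it may replace $V_\A(t)$ by $-\nu P_\B(t)$ at a free end of $\A$, or do the same with $\A$ and $\B$ exchanged. The moduli of all the new factors add up to at most $C\langle v_\A,v_\B\rangle$. Also $\|D(k_l)\|\le C_mr_l^{-1}e^{-mr_l}$ for every $m$, and this absorbs the polynomials at the boundary ends. With (\ref{V}), we obtain
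\[
|\partial_{\mathcal T}\Phi|\le|e^{-S}|\prod_{\{\A,\B\}\in\mathcal T}C\langle v_\A,v_\B\rangle\prod_l\frac{C_me^{-mr_l}}{r_l}\prod_{\text{free ends}}\big(1+U(t)^{1/2}\big).
\]

(II) {\it The vertex times.} For a free end at time $t$, let $d_t\le1$ be the distance to the next vertex time in its cell, or to the right end of the cell if there is none. The function $U$ is constant on $[t,t+d_t)$, and these intervals are disjoint. Therefore
\[
e^{-\delta\int U\,dt}\prod_{\text{free ends}}\big(1+U(t)^{1/2}\big)\le\prod_{\text{free ends}}Cd_t^{-1/2}.
\]
Now apply Proposition~\ref{prp:stab}. The remaining factors depend only on cells, labels and the real momenta $q_l$. By Lemma~\ref{lm:cell}, the sum over the kinds of the ends and the integration over the vertex times give at most $C^{m_\Delta}\sqrt{m_\Delta!}$ for a cell $\Delta$ containing $m_\Delta$ ends. All these ends belong to one molecule.

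(III) {\it Reduction to trees of molecules.} Insert (\ref{chi}), and expand each $\langle v_\A,v_\B\rangle$ into pairs of molecules. The trees within the groups and the tree between the groups combine into one tree on the molecules. A given tree arises at most once for each division of its edges into the two kinds, which costs a factor $2$ per edge.

An edge contributes only if two intervals $J_l$ overlap. Hence $\diam X\le\sum_l\ell_l$. Also, $|X|$ is at most twice the number of lines. By (\ref{W}), the weights $e^{|X|}W_R(\diam X)$ can be distributed over the lines.

We thus consider molecules on the whole of $\mathbb Z$, with the translation invariant measure
\begin{equation}\label{rho}
d\rho(\M)=\frac1{n!}\prod_\Delta\sqrt{m_\Delta!}\ \prod_{l=1}^nC|\alpha|\,W_R(\ell_l)\,\frac{e^{-mr_l}}{r_l}\,\mathsf w(r_l,n_l,\ell_l)\,d^3q_l .
\end{equation}
Here $n$, the cells of the ends and the labels are summed over, and $m$ is a large fixed number. Dropping the disjointness of the supports, we bound the sum in the proposition by
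\begin{equation}\label{treesum}
\sum_{i\ge1}\frac1{(i-1)!}\int\one(j\in\supp\M_1)\sum_{\text{trees on }\{1,\dots,i\}}\ \prod_{\{a,b\}}C\langle v_{\M_a},v_{\M_b}\rangle\ \prod_{a=1}^id\rho(\M_a).
\end{equation}

(IV) {\it Summation.} By (\ref{wsum}), for large $m$,
\[
\int\frac{e^{-mr}}r\sum_n\mathsf w(r,n,\ell)\,e^{2\delta(n+r\ell+2)}\,d^3q\le C\int_0^\infty re^{-\delta r\ell}\,dr\le\frac C{\ell^2}.
\]
Together with (\ref{W}) and Lemma~\ref{lm:mol}, this gives
\begin{equation}\label{molnorm}
\int\one(j\in\supp\M)\,e^{2\delta\|v_\M\|}\,d\rho(\M)\le C|\alpha|,
\end{equation}
uniformly in $R$. By translation invariance, for every cell $\Delta$,
\[
\int v_\M(\Delta)\,e^{\delta\|v_\M\|}\,d\rho(\M)=\int\one(\min\supp\M=0)\,\|v_\M\|\,e^{\delta\|v_\M\|}\,d\rho(\M)\le C|\alpha| .
\]
Let $I_h(\M)$ be the sum over trees with root $\M$ and depth at most $h$. Then $I_0=1$ and
\[
I_{h+1}(\M)=\exp\Big(C\int\langle v_\M,v_{\M'}\rangle\,I_h(\M')\,d\rho(\M')\Big).
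\]
For small $|\alpha|$, induction gives $I_h(\M)\le e^{\delta\|v_\M\|}$ for all $h$. So (\ref{treesum}) is bounded by (\ref{molnorm}). \qed

In particular, both sides of (\ref{polymer}) are holomorphic in a disc $|\alpha|<\alpha_0$ which does not depend on $N$. They have the same Taylor series, so they agree in that disc.

\section{The free energy}

We use the following standard theorem, see \cite{kp} and \cite[Theorem 5.4]{fv}. Suppose that $\z^+\ge|\z|$ and $\sup_j\sum_{X\ni j}\z^+(X)e^{|X|}\le1$. Then the right side of (\ref{polymer}) is the exponential of
\[
\sum_{i\ge1}\ \sum_{X_1,\dots,X_i}\varphi(X_1,\dots,X_i)\prod_a\z(X_a).
\]
The coefficients $\varphi$ depend only on the intersection graph of the sets, and they vanish unless this graph is connected. Moreover,
\begin{equation}\label{kp}
\sum_{i\ge1}\ \sum_{X_1\cup\dots\cup X_i\ni j}|\varphi(X_1,\dots,X_i)|\prod_a\z^+(X_a)\le\sum_{X\ni j}\z^+(X)e^{|X|}.
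\end{equation}

\begin{prp}\label{prp:free}
On each compact set of admissible parameters, and for small $|\alpha|$,
\[
Z(N)=\exp(-NF+f_N).
\]
The functions $F$ and $f_N$ are holomorphic in $(p,\zeta,\nu,\alpha)$, and $F$ does not depend on $Q,Q'$. They satisfy
\[
|F|\le C|\alpha|,\qquad|f_N|\le C|\alpha|\log(2+N).
\]
If $Q=Q'=0$, then also $|f_{N+1}-f_N|\le C|\alpha|/N$. Finally, $F/\zeta$ is locally independent of $\zeta$ and $\nu$.
\end{prp}

\prf Let $Q=Q'=0$ first. Let $c(d)$ be the sum of the terms of the logarithm for which $\bigcup X_a$ has minimum $1$ and maximum $d$. Apply (\ref{kp}) with $\z^+(X)=2|\z(X)|W_R(\diam X)$. By (\ref{W}) and Proposition~\ref{prp:act},
\[
\sum_d|c(d)|\,W_R(d)\le C|\alpha|,\qquad\text{hence}\qquad\sum_{d\ge R}|c(d)|\le\frac{C|\alpha|}R .
\]
Translation invariance gives $\log Z(N)=\sum_{d\le N}(N-d+1)c(d)$. So
\[
F=-\sum_dc(d),\qquad f_N=-\sum_d\min(d-1,N)\,c(d),
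\]
and the bounds follow. General $Q,Q'$ affect only the terms containing cell $1$ or cell $N$. By (\ref{kp}), these terms add up to $O(|\alpha|)$.

By Lemma~\ref{lm:sect}, $F$ is locally independent of $\nu$. By the same lemma, $Z(mN)$ at the parameter $(1+\frac1m)\zeta$ equals $Z((m+1)N)$ at $\zeta$. The logarithms agree as well, since both vanish at $\alpha=0$. Letting $N\to\infty$ gives $F((1+\frac1m)\zeta)=(1+\frac1m)F(\zeta)$ for all large $m$. Hence $\zeta\partial_\zeta F=F$. \qed

\chapter{PROOF OF THE MAIN THEOREMS}\label{ch:proof}

For admissible parameters we define
\[
E=E_b+F/\zeta .
\]
Its Taylor coefficients in $\alpha$ are holomorphic on the admissible set, and they are locally independent of $\zeta$ and $\nu$.

\section{Parameters for the fast charge}\label{sec:par}

Fix $1<p_1<p_2$ and $0<\eta<\min(\gamma_0,\eta_0/2)$. For small $\mu>0$, put
\begin{equation}\label{par}
\gamma=\eta-\mu,\qquad\zeta=ie^{i\gamma},\qquad\nu=e^{-i\eta},
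\end{equation}
so that $b_1=ie^{-i\mu}$ and $b_2=ie^{-i(\mu+\eta)}$. Consider the rectangle
\[
\mathcal R=\{p:\ p_1\le\Re p\le p_2,\ |\Im p|\le2p_2\mu\}.
\]
For $p\in\mathcal R$ and small $\mu$, we have
\[
\Re b_1>\frac\mu2,\quad\Re b_2>\sin\eta,\quad|\Re(b_1p)|\le3p_2\mu,\quad\Im(b_1p)-|b_1|>\frac{p_1-1}2 .
\]
So there is $M$, depending only on $p_1,p_2,\eta$, such that $(p,\lambda\zeta,\nu)$ is interior to $\mathfrak A(M,\mu/2)$ for all $p\in\mathcal R$ and $\lambda\in[1,4]$. We fix $\mu<\eta$ so small that $\mu/2\le\mu_0(M)$. These triples are then of type II.

For the same $\zeta,\nu$ and all $\lambda>0$, the triples with $p$ in the strip
\[
\mathcal S=\{p:\ |\Re(b_1p)|<\Re b_1\}
\]
are of type I. The strip contains $(-1,1)$ and the ray $\arg p=\mu$. It meets $\mathcal R$, and it does so only in the upper half-plane.

\section{The first order}

Let $Q=Q'=0$, and suppose that the triple is of type I. Put
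\[
\Theta(k)=b_1(|k|-pk_3)+\tfrac12b_2|k|^2 .
\]
The diagram with a single line shows that the coefficient of $\alpha$ in $\log Z(T)$ is
\begin{equation}\label{first}
\zeta^2p^2\int D_{33}(k)\Big(\frac T{\Theta(k)}-\frac{1-e^{-T\Theta(k)}}{\Theta(k)^2}\Big)d^3k .
\end{equation}
The second term is $O(\log T)$. Taking $\nu=1$, we read off
\begin{equation}\label{E1}
E_1(p)=\frac1\pi\int_0^\infty r\kappa(r)^2dr-\frac{p^2}{2\pi}\int_0^\infty dr\,\kappa(r)^2\int_{-1}^1\frac{(1-c^2)\,dc}{1+r/2-pc}.
\end{equation}

\section{Proof of Theorem~\ref{thm1}}

Let $p$ lie in the cut plane $\C\setminus\{p\in\R:|p|\ge1\}$. The triple $(p,\zeta,1)$ is of type I exactly when $\Re(\zeta(1\pm p))>0$ for both signs. These $\zeta$ form a nonempty open convex set. So the Taylor coefficients of $E$ define holomorphic functions $E_n(p)$ on the cut plane.

The parameters (\ref{par}) define holomorphic coefficients near $\mathcal R$. Take $p\in\mathcal R$ close to the ray $\arg p=\mu$. We can move $\nu$ from $e^{-i\eta}$ to $1$ along the unit circle, with $b_1$ fixed, through triples of type I. So at such $p$ the new coefficients equal $E_n(p)$. By the identity theorem, they equal $E_n$ on $\mathcal R\cap\{\Im p>0\}$.

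Thus each $E_n$ continues from above across $(1,\infty)$. Proposition~\ref{prp:free} gives local bounds $|E_n|\le C^n$, and convergence near $\mathcal K$ follows by compactness.

(i) For $0\le p<1$, take $\zeta=\nu=1$ and $Q'=Q$. Then
\[
\langle\Psi_Q,e^{-NH(p)}\Psi_Q\rangle=\exp\big(-NE+O(\log N)\big).
\]
So the spectral measure of every $\Psi_Q$ has its lowest point at $E$. These vectors span a dense set, which proves (i).

(ii) Let $p$ approach $(1,\infty)$ from above in (\ref{E1}). The denominator vanishes at $c_r=(1+r/2)/p$, which lies in $(0,1)$ exactly when $r<2(p-1)$. For these $r$, the imaginary part of the inner integral tends to $\pi(1-c_r^2)/p$. This gives (\ref{width}). The leading term is positive, because $\kappa$ is analytic and not identically zero. \qed

\section{Proof of Theorem~\ref{thm2}}

We use the parameters (\ref{par}). For $T\ge1$, put $N=\lfloor T\rfloor$ and $\lambda=T/N$. Then $Z(T)$ equals $Z(N)$ at the parameter $\lambda\zeta$. By Proposition~\ref{prp:free},
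\begin{equation}\label{ZT}
Z(T)=e^{-T\zeta(E-E_b)+f(T)},\qquad|f(T)|\le C|\alpha|\log(2+T).
\end{equation}
This also holds for $0<T\le1$. There $Z(T)$ is bounded and holomorphic in $\alpha$, and it equals $1$ at $\alpha=0$. We always take the branch of $f$ that vanishes at $\alpha=0$. It is continuous in $T$.

(i) For $0\le\eta'\le\eta$, the triples $(p,ie^{i(\eta'-\mu)},e^{-i\eta'})$ are sectorial. Let $H_\nu=E_b+K/\zeta$, which does not depend on $\zeta$. By Lemma~\ref{lm:sect}, there is $y>0$ such that a neighbourhood of $iy$ lies in the resolvent set of $H_\nu$ for all $\nu$ near this arc.

For $z$ in this neighbourhood, the function $\langle\Psi_{Q'}^{\bar\nu},(H_\nu-z)^{-1}\Psi_Q^\nu\rangle$ is holomorphic in $\nu$. It is constant for real $\nu$ near $1$, and hence constant along the arc. At the end of the arc we write the resolvent as a Laplace transform and insert (\ref{ZT}):
\begin{equation}\label{laplace}
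\langle\Psi_{Q'},(H(p)-z)^{-1}\Psi_Q\rangle=\zeta\int_0^\infty e^{-T\zeta(E-z)}e^{f(T)}\,dT .
\end{equation}
Since $\Re(\zeta(E-z))=\Im(e^{i\gamma}(z-E))$, the right side is holomorphic on $\mathbb H$. The set $\mathbb H\cap\{\Im z>0\}$ is convex, so (\ref{laplace}) holds on all of it.

Finally, $\mathbb H\cap\R=(\Re E-\frac\Gamma2\cot\gamma,\infty)$. On this half-line the spectral measure of each vector in $\mathcal D$ has an analytic density. Absolute continuity follows because $\mathcal D$ is dense.

(ii) Let $Q=Q'=0$. We claim that
\begin{equation}\label{slow}
|f(T')-f(T)|\le C|\alpha|\qquad\text{for }T\le T'\le2T,
\end{equation}
locally uniformly for $p$ in a connected open set containing $\mathcal S\cup\mathcal R$.

For $T\le1$ this follows from (\ref{ZT}). For $T\ge1$, take $N,\lambda$ as above, and put $N'=\lfloor T'/\lambda\rfloor$ and $\lambda'=T'/N'$. Then $N\le N'\le2N$ and $0\le\lambda'-\lambda\le2/N'$. The increment bound of Proposition~\ref{prp:free} gives
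\[
|f_{N'}(\lambda\zeta)-f_N(\lambda\zeta)|\le C|\alpha| .
\]
Cauchy's estimate in $\zeta$ gives
\[
|f_{N'}(\lambda'\zeta)-f_{N'}(\lambda\zeta)|\le C|\alpha|\,\frac{\log(2+N')}{N'} .
\]
Together these prove (\ref{slow}).

Let $B_T(p)$ be the coefficient of $\alpha$ in $f(2T)-f(T)$. By (\ref{slow}) and Cauchy's estimate in $\alpha$, the family $B_T$ is locally bounded, and
\[
f(2T)-f(T)=\alpha B_T(p)+O(\alpha^2)
\]
uniformly in $T$. For $p\in(-1,1)$, formula (\ref{first}) gives
\[
B_T(p)=-\zeta^2p^2\int D_{33}(k)\,\frac{e^{-T\Theta(k)}-e^{-2T\Theta(k)}}{\Theta(k)^2}\,d^3k .
\]
Substitute $k\to k/T$. By dominated convergence and Frullani's integral,
\[
\lim_{T\to\infty}B_T(p)=-\log2\;\frac{p^2}{2\pi}\int_{-1}^1\frac{1-c^2}{(1-pc)^2}\,dc=-\beta(p)\log2,
\]
with $\beta$ as in (\ref{beta}). By Vitali's theorem, the limit persists on $\mathcal S\cup\mathcal R$, with $\beta$ continued through the upper half-plane. For real $p>1$, this is the function in the theorem. Summing over dyadic times and using (\ref{slow}), we obtain
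\begin{equation}\label{fasym}
\limsup_{T\to\infty}\Big|\frac{f(T)}{\log T}+\alpha\beta(p)\Big|\le C\alpha^2 .
\end{equation}

On the ray in the theorem, $\zeta(E-z)=w$. By (\ref{slow}), $|f(x/w)-f(1/w)|\le C\alpha(1+|\log x|)$ for all $x>0$. So (\ref{laplace}) yields
\[
(E-z)G(z)=\int_0^\infty e^{-x}e^{f(x/w)}\,dx=e^{f(1/w)}\big(1+O(\alpha)\big).
\]
Together with (\ref{fasym}), this proves (\ref{expo}).

If $G$ were meromorphic near $E$, the quotient in (\ref{expo}) would converge to an integer. This is impossible for small $\alpha$, because $\Im\beta(p)=1/p$. \qed

\section{Proof of Theorem~\ref{thm3}}

Fix $\gamma_0>0$, and take $\gamma<\gamma_0$ from Theorem~\ref{thm2}. Let $z=\Re E+x\Gamma/2$, with $x$ in a compact subset of $(-\cot\gamma,\infty)$. Then $w=\zeta(E-z)$ satisfies
\[
\Re w=\tfrac12\Gamma(\cos\gamma+x\sin\gamma).
\]
By (\ref{width}), both $\Re w$ and $|w|$ are comparable to $\alpha$. In (\ref{laplace}) we substitute $T=T'/\alpha$. By (\ref{ZT}) and dominated convergence,
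\[
(E-z)G(z)=w\int_0^\infty e^{-Tw}e^{f(T)}\,dT\longrightarrow1\qquad(\alpha\downarrow0),
\]
uniformly in $x$.

The spectral density is $\pi^{-1}\Im G$. In the variable $x$, it therefore converges to $\pi^{-1}(1+x^2)^{-1}$, locally uniformly on $(-\cot\gamma,\infty)$. The limiting law gives the complement of this half-line the mass $\gamma/\pi$. Both measures have total mass $1$, so the upper limit of their distance is at most $2\gamma/\pi$.

The number $E$ does not depend on $\gamma_0$, and $\gamma_0$ is arbitrary. So the distance tends to zero. Taking Fourier transforms proves the last assertion. \qed

\chapter{APPENDIX: TWO COUNTING LEMMATA}

\begin{lm}\label{lm:cell}
Consider a cell containing $m$ numbered ends. Sum over all ways of declaring them free, boundary or paired in contacts, and integrate $\prod_{\rm free}d_t^{-1/2}$ over the vertex times. The result is at most $C^m\sqrt{m!}$.
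\end{lm}

\prf In this proof, $\Gamma(\cdot)$ is Euler's function. Suppose that there are $j$ contact pairs, $f$ free ends and $o$ boundary ends, so that $m=2j+f+o$. There are at most $m!/(2^jj!\,f!\,o!)$ such choices. The vertex times can be ordered in $(j+f)!$ ways. For each order, Dirichlet's integral over the gaps gives
\[
\frac{\pi^{f/2}}{\Gamma(1+j+f/2)} .
\]
Since $(j+f)!/(j!f!)\le2^m$, Stirling's formula bounds the product of these three numbers by
\[
\frac{C^m\,m!}{o!\,\Gamma(1+(m-o)/2)}\le\frac{C_1^m\,m!}{\Gamma(1+m/2)}\le C_2^m\sqrt{m!}\,.
\]
There are at most $(m+1)^2$ triples $(j,f,o)$. \qed

\begin{lm}\label{lm:mol}
Let $w_{ij}=w_{ji}\ge0$ for $i,j\in\mathbb Z$, and let $\epsilon=\sup_i\sum_jw_{ij}$. Consider the connected multigraphs on finite subsets of $\mathbb Z$ that contain the vertex $0$ and have at least one edge. Loops are allowed. Let $n_{ij}$ be the edge multiplicities and $m_i$ the degrees. If $\epsilon$ is small, then
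\[
\sum_{\text{multigraphs}}\ \prod_{i\le j}\frac{w_{ij}^{n_{ij}}}{n_{ij}!}\ \prod_i\sqrt{m_i!}\le C\epsilon .
\]
\end{lm}

\prf Let $\xi_i$ be independent standard Gaussian variables. Then $\sqrt{m!}\le2^m\,\mathbb E|\xi_i|^m$. So we may replace each $w_{ij}$ by $y_{ij}=4w_{ij}|\xi_i||\xi_j|$, omit the last product, and take the expectation. On a vertex set $X$,
\[
\sum_{i\le j}y_{ij}\le4\epsilon\sum_{i\in X}\xi_i^2 .
\]
The set $X=\{0\}$ contributes at most $\mathbb E(e^{4\epsilon\xi_0^2}-1)\le C\epsilon$.

If $|X|=n\ge2$, each multigraph contains a spanning tree. We use $e^y-1\le ye^y$ on its edges and sum the other multiplicities freely. For $\epsilon\le\frac1{16}$, the contribution of $X$ is at most
\[
\sum_{\text{trees on }X}\ \prod_{\{i,j\}}4w_{ij}\ \prod_{i\in X}\mathbb E\big(|\xi_i|^{d_i}e^{\xi_i^2/4}\big),
\]
where the $d_i$ are the degrees in the tree. Each expectation is at most $C^{d_i}(d_i-1)!$.

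We sum over $X\ni0$ by numbering the other $n-1$ vertices and dividing by $(n-1)!$. For a fixed tree, the positions of these vertices give at most $(4\epsilon)^{n-1}$. By Cayley's formula, there are $(n-2)!/\prod_i(d_i-1)!$ trees with given degrees. There are at most $4^n$ degree sequences. The total is therefore at most $\sum_{n\ge2}(C\epsilon)^{n-1}$. \qed

\begin{thebibliography}{99}

\bibitem{ab} A. Abdesselam, The ground state energy of the massless spin-boson model, Ann. Henri Poincar\'e 12 (2011).

\bibitem{ah} A. Abdesselam, D. Hasler, Analyticity of the ground state energy for massless Nelson models, Comm. Math. Phys. 310 (2012).

\bibitem{ar} A. Abdesselam, V. Rivasseau, Trees, forests and jungles: a botanical garden for cluster expansions, in: Constructive Physics, Lecture Notes in Physics 446, Springer, 1995.

\bibitem{bcfs} V. Bach, T. Chen, J. Fr\"ohlich, I. M. Sigal, The renormalized electron mass in non-relativistic quantum electrodynamics, J. Funct. Anal. 243 (2007).

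\bibitem{bfs1} V. Bach, J. Fr\"ohlich, I. M. Sigal, Quantum electrodynamics of confined nonrelativistic particles, Adv. Math. 137 (1998).

\bibitem{bfs2} V. Bach, J. Fr\"ohlich, I. M. Sigal, Renormalization group analysis of spectral problems in quantum field theory, Adv. Math. 137 (1998).

\bibitem{bn} F. Bloch, A. Nordsieck, Note on the radiation field of the electron, Phys. Rev. 52 (1937).

\bibitem{bk} D. Brydges, T. Kennedy, Mayer expansions and the Hamilton--Jacobi equation, J. Stat. Phys. 48 (1987).

\bibitem{ch1} T. Chen, Operator-theoretic infrared renormalization and construction of dressed 1-particle states in non-relativistic QED, arXiv:math-ph/0108021.

\bibitem{ch2} T. Chen, Infrared renormalization in non-relativistic QED and scaling criticality, J. Funct. Anal. 254 (2008).

\bibitem{cfp} T. Chen, J. Fr\"ohlich, A. Pizzo, Infraparticle scattering states in non-relativistic QED: I. The Bloch--Nordsieck paradigm, Comm. Math. Phys. 294 (2010).

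\bibitem{dfp} W. De Roeck, J. Fr\"ohlich, A. Pizzo, Absence of embedded mass shells: Cerenkov radiation and quantum friction, Ann. Henri Poincar\'e 11 (2010).

\bibitem{fk} C. M. Fortuin, P. W. Kasteleyn, On the random-cluster model I, Physica 57 (1972).

\bibitem{ft} I. Frank, I. Tamm, Coherent visible radiation of fast electrons passing through matter, C. R. Acad. Sci. URSS 14 (1937).

\bibitem{fv} S. Friedli, Y. Velenik, Statistical Mechanics of Lattice Systems, Cambridge University Press, 2017.

\bibitem{fp} J. Fr\"ohlich, A. Pizzo, Renormalized electron mass in nonrelativistic QED, Comm. Math. Phys. 294 (2010); arXiv:0908.1858.

\bibitem{gi} V. L. Ginzburg, Quantum theory of radiation of an electron uniformly moving in a medium, J. Phys. USSR 2 (1940).

\bibitem{gjs} J. Glimm, A. Jaffe, T. Spencer, The particle structure of the weakly coupled $P(\varphi)_2$ model and other applications of high temperature expansions, in: Constructive Quantum Field Theory, Lecture Notes in Physics 25, Springer, 1973.

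\bibitem{hh} D. Hasler, I. Herbst, Absence of ground states for a class of translation invariant models of non-relativistic QED, Comm. Math. Phys. 279 (2008); arXiv:math-ph/0702096.

\bibitem{hs} D. Hasler, O. Siebert, Ground states for infrared renormalized translation-invariant non-relativistic QED, arXiv:2207.09559.

\bibitem{ka} T. Kato, Perturbation Theory for Linear Operators, 2nd ed., Springer, 1976.

\bibitem{kp} R. Koteck\'y, D. Preiss, Cluster expansion for abstract polymer models, Comm. Math. Phys. 103 (1986).

\bibitem{mi} D. Mitrouskas, Absence of excited bound states for all fibers of the Fr\"ohlich polaron at weak coupling, arXiv:2611.09586.

\bibitem{sc} T. Schmidt, The Fr\"ohlich polaron at large total momentum in $d=3$, arXiv:2610.16081.

\bibitem{si} I. M. Sigal, Ground state and resonances in the standard model of the non-relativistic QED, J. Stat. Phys. 134 (2009).

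\end{thebibliography}

\end{document}
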